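\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{stat}{}[section]
\newenvironment{lemma}{\begin{stat}{\bf Lemma.}}{\end{stat}}
\newenvironment{theorem}{\begin{stat}{\bf Theorem.}}{\end{stat}}
\newenvironment{proposition}{\begin{stat}{\bf Proposition.}}{\end{stat}}
\newenvironment{corollary}{\begin{stat}{\bf Corollary.}}{\end{stat}}
\newenvironment{conjecture}{\begin{stat}{\bf Conjecture.}}{\end{stat}}
\newenvironment{remark}{\begin{stat}{\bf Remark.}\rm}{\end{stat}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sH}{\mathcal{H}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{Supp}

\title[Uniformisation by ramified covers of affine space]{Uniformisation by ramified covers of affine space:\\ beyond a conjecture of Iitaka}
\author{Claude}
\date{Autonomous unpublished manuscript}
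\subjclass[2020]{32Q30, 32J27, 32H30, 32U05}
\keywords{universal cover, Albanese map, algebroid function}

\begin{document}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold whose universal cover is a finite ramified cover of $\C^n$. We prove that, up to finite \'etale cover, $X$ is a finite ramified cover of a torus with the same fundamental group. More generally we determine the compact K\"ahler manifolds whose universal cover maps properly onto an affine space. Iitaka's conjecture is the unramified case.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is Iitaka's uniformisation problem.

\begin{conjecture} {\rm ($I_n$)}
A compact K\"ahler manifold with universal cover $\C^n$ has a finite \'etale cover which is a torus.
\end{conjecture}

After the work of Nakayama \cite{Nak99a, Nak99b}, which covers dimension at most three, H\"oring, Peternell and Radloff \cite{HPR11} proved $I_4$ under each of four additional hypotheses. Quasi-projective and compactifiable universal covers were studied in \cite{CHK13, CH13}. In the appendix to \cite{CH13} Campana derived $I_n$ from his abelianity conjecture for special manifolds. A proof of that conjecture, and hence of $I_n$ for all $n$, is given in the recent preprint \cite{Ope26}.

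These approaches to $I_n$ start from the theorem of Kobayashi and Ochiai \cite{KO75}: a quotient of $\C^n$ does not dominate a positive-dimensional variety of general type. We show that the uniformisation statement survives if $\C^n$ is replaced by an arbitrary finite analytic cover of $\C^n$, for which the theorem of Kobayashi and Ochiai is false.

We call a connected normal complex space \emph{algebroid} if it has a proper surjective holomorphic map onto some $\C^k$. There is no condition on the branch locus, and no compatibility with a group action. A manifold is \emph{Liouville} if all its negative plurisubharmonic functions are constant. Here is the main result.

\begin{theorem} \label{main}
Let $X$ be a compact K\"ahler manifold of any dimension, with universal cover $\tilde X$. The following conditions are equivalent.
\begin{enumerate}
\item $\tilde X$ is algebroid;
\item $\tilde X$ is the image of an algebroid space under a holomorphic map;
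\item $\tilde X$ is Liouville and receives a dominant holomorphic map from an algebroid space;
\item some finite \'etale cover of $X$ has free abelian fundamental group and surjective Albanese map.
\end{enumerate}
\end{theorem}

\begin{corollary} \label{cormain}
Let $X$ be a compact K\"ahler manifold of dimension $n$. Then $\tilde X$ is a finite ramified cover of $\C^n$ if and only if some finite \'etale cover $X' \to X$ has a finite map onto a torus which induces an isomorphism of fundamental groups. If moreover $\tilde X$ is contractible, then $X'$ is a torus. In particular $I_n$ holds.
\end{corollary}

The theorem is not contained in the abelianity theorem. Indeed let $X$ be a double cover of a simple abelian variety $A$ of dimension at least two, branched along a smooth ample divisor. Then $\pi_1(X) \simeq \pi_1(A)$ \cite{Nor83}, so $\tilde X$ is a double cover of $\C^n$. Yet $K_X$ is ample and $X$ is even Kobayashi hyperbolic \cite{NWY07}. Our proof uses neither \cite{Ope26} nor the minimal model program.

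The essential implication is from (3) to (4). In Section 2 a volume estimate for plurisubharmonic envelopes shows that $\pi_1(X)$ has subexponential growth; we make no claim of novelty for this intermediate step. It remains to exclude groups of intermediate growth, which cannot be done with linear representations.

The principle replacing the theorem of Kobayashi and Ochiai is classical \cite{Sel34}: the ramification of the graph of an algebroid function is bounded by the growth of the function. It has been used in higher dimension by Noguchi \cite{Nog85} and Yamanoi \cite{Yam10}. We give the version we need in Section 3.

A non-abelian part of $\pi_1(X)$ could come from the ramification and the multiple fibres of the Albanese map. We exclude this in Section 4. The ramification which escapes the principle above is supported on the fixed loci of finitely many deck transformations, and these loci turn out to be negligible.

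It could also come from the fibres of the Albanese map. In Section 5 we construct harmonic maps of these fibres into a Hilbert space, show that they fit together to pluriharmonic functions on $\tilde X$, and get a contradiction from their Gauss map. Splitting the problem along the Albanese map and studying Gauss maps with Hilbert coefficients are also features of \cite{Ope26}; the discreteness argument we use goes back to Mok \cite{Mok00}, cf.\ \cite{CCE15}.

We do not know whether the Liouville property alone implies (4).

\begin{center}
{\bf Notation}
\end{center}

Manifolds are connected, and a map is dominant if it is submersive at some point. We set $dd^c = i\partial\bar\partial$. Plurisubharmonic (psh) functions are not identically $-\infty$. The letter $C$ denotes positive constants.

We write $\Gamma = \pi_1(X)$, and $X_G$ for the Galois cover attached to a quotient $G$ of $\Gamma$. The \emph{fibre group} of a surjective map $X \to B$ is the image in $\Gamma$ of the fundamental group of a connected component of a general fibre. It is finitely generated and normal.

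Recall that almost solvable groups are stable under extensions, and that an amenable complex linear group is almost solvable \cite{Tit72}. An infinite finitely generated amenable group does not have property (T), so it has a unitary representation with non-zero reduced cohomology $\bar H^1$ \cite{Mok95, KS97}, \cite[Thm.6.1]{Sha00}.

\section{Envelopes on infinite covers}

In this section we construct quasi-psh functions which are very negative on a given compact set, but almost zero outside a set of controlled volume. We have to allow some ramification.

Let $(B,\theta)$ be a compact K\"ahler manifold of dimension $b$ and $\Sigma = \sum \Sigma_i$ a simple normal crossing divisor, possibly empty. Let $s_i$ be the section defining $\Sigma_i$, with a smooth metric such that $|s_i|^2 \le 1/2$. An \emph{orbifold datum} is a surjection $\tau: \pi_1(B \setminus \Sigma) \to G$ such that the images of the meridians have finite order, say dividing $e \ge 2$. The corresponding cover extends to a normal space $B_G$, on which $G$ acts properly with quotient $B$.

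Let $M$ be the quotient of $B_G$ by a subgroup of $G$. Cover $B$ by finitely many polydiscs in which $\Sigma$ is a union of hyperplanes $t_j=0$. The components $M_a$ of their preimages in $M$ are finite quotients of polydiscs, obtained by extracting the roots $t_j^{1/e}$. A partition of unity on $B$ lifts to a partition of unity $(\chi_a)$ on $M$. Join two indices if the supports meet, and let $d_a$ be the distance of $a$ to a fixed index. We use the calculus of Bedford and Taylor \cite{GZ17} in these charts. Smooth functions are understood to be locally pull-backs from $B$, and volumes refer to $\theta^b$.

\begin{lemma} \label{envelope}
Let $\phi \le 0$ be a smooth function on $M$ with compact support $S$, and let $t \ge 1$ be such that $t\theta + dd^c\phi \ge 0$. The largest $\theta$-psh function $u \le \phi$ satisfies $u \ge \min \phi$ and
$$ \vol \{u < -1\} \le t^b \vol(S). $$
\end{lemma}

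\begin{proof}
The first inequality is clear. For a small $c>0$ independent of $m$, the function $-c\sum_a \max(m-d_a,0)\chi_a$ is $\theta$-psh, because $\sum \chi_a = 1$ and neighbouring coefficients differ by at most one. For $m \gg 0$ it is smaller than $\phi$. Hence $u$ has compact support.

By Stokes' theorem $u$ and $\max(u,-1)$ have the same Monge--Amp\`ere mass on a large compact set. Their measures agree on $\{u>-1\}$, so
$$ \vol\{u<-1\} \le \int_{\{u \le -1\}} (\theta + dd^c u)^b. $$
By balayage the last measure vanishes on $\{u<\phi\}$. On $\{u=\phi\}$ it is at most $(t\theta+dd^cu)^b \le (t\theta + dd^c\phi)^b$, by the inequality for the measure of $\max(u,\phi)=\phi$. Since $\{u = \phi \le -1\} \subset S$, the integral is at most $\int_S (t\theta+dd^c\phi)^b = t^b\vol(S)$.
\end{proof}

\begin{proposition} \label{growth}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$ such that $\tilde X$ is Liouville. Then $\Gamma$ has subexponential growth. In particular it is amenable.
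\end{proposition}

\begin{proof}
Normalise $\int_X \omega^n = 1$ and choose a smooth $\chi \ge 0$ with compact support such that $\sum_\gamma \chi \circ \gamma = 1$. For an $\omega$-psh function $u \le 0$ set $v(\gamma) = -\int (u \circ \gamma)\, \chi\, \omega^n$. Fix $0<\delta<1$ and a finite symmetric generating set. We claim that there is a constant $C_\delta$, independent of $u$, such that
$$ v(\gamma s) \ge (1-\delta) v(\gamma) - C_\delta $$
for all $\gamma$ and all generators $s$. We may assume $\gamma=1$. If the claim fails, there are $s$ and functions $u_j$ with $v_j(s) < (1-\delta)v_j(1) - j$. Then $v_j(1) \to \infty$, and a subsequence of $u_j/v_j(1)$ converges in $L^1_{\rm loc}$ to a non-positive psh function. Two of its averages differ, contradicting the Liouville property.

Apply Lemma \ref{envelope} to $-t\phi_0$, where $t \ge 1$ and $0 \le \phi_0 \le 1$ is a cut-off function equal to one on $\supp \chi$. Then $v(1)=t$, so $v(\gamma) \ge (1-\delta)^{|\gamma|}t - C_\delta/\delta$. For $t = (2+C_\delta/\delta)(1-\delta)^{-r}$ we obtain
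$$ \#\{|\gamma| \le r\} \le \sum_\gamma (v(\gamma)-1)^+ \le \int (-u-1)^+ \omega^n \le C t^{n+1}. $$
Thus the growth rate is at most $(1-\delta)^{-n-1}$, for every $\delta$.
\end{proof}

The second application is a mass concentration statement in the spirit of \cite{DP04}.

\begin{lemma} \label{poles}
Given an orbifold datum, let $h \in G$ be an element whose centraliser has infinite index. For every $\varepsilon>0$ there is an $\varepsilon\theta$-psh function $u \le 0$ on $B_G$ with the following property: for all $i$, we have $u \le \log|s_i|^2$ near every component of the preimage of $\Sigma_i$ which is fixed pointwise by $h$.
\end{lemma}

\begin{proof}
It suffices to treat one index $i$. Let $M$ be the quotient of $B_G$ by the centraliser; it has infinite volume. The image $E \subset M$ of the components in question is compact. Indeed if $\gamma$ moves a fixed point of $h$ into a given compact set, then $\gamma h \gamma^{-1}$ lies in a finite set, so $\gamma$ lies in finitely many cosets of the centraliser.

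Let $\chi$ be the sum of those $\chi_a$ whose support meets $E$. It equals one near $E$ and vanishes near the rest of the preimage of $\Sigma_i$. For fixed $m \ge 1/\varepsilon$, the functions $m\chi\log(|s_i|^2+\eta)$, $0<\eta \le 1/2$, therefore satisfy the hypothesis of Lemma \ref{envelope} with $t$ independent of $\eta$. As $\eta \to 0$ their envelopes decrease to a function which is at least $-1$ outside a set of finite volume, hence is $\theta$-psh. Divide it by $m$ and pull it back to $B_G$.
\end{proof}

\section{Value distribution on algebroid spaces}

The purpose of this section is to show that certain functions grow too slowly to carry any positivity. Let $(B,\theta)$, $\Sigma$ and $e$ be as above. For small $c>0$ the current
$$ \theta' = \theta + c \sum dd^c |s_i|^{2/e} $$
is an orbifold K\"ahler form: it is comparable to the Euclidean form in the coordinates $t_j^{1/e}$. In particular $\theta \le C\theta'$ and
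\begin{equation} \label{cone}
\theta^b \le C\, |s_\Sigma|\, \theta'^{\,b}, \qquad s_\Sigma = \textstyle\prod s_i .
\end{equation}
Let $\pi: V_0 \to \C^k$ be a finite surjective map from a connected normal space, and $\zeta: V_0 \dashrightarrow B$ a dominant meromorphic map. We use the coordinates $w_1,\dots,w_k$ of $\C^k$ as local coordinates on $V_0$, and write $|\zeta^*\theta'|$ for the trace in these coordinates. Throughout the section we assume:
\begin{itemize}
\item[$(*)$] $V_0$ carries a non-constant real pluriharmonic function $f$ such that $df$ is bounded with respect to $\zeta^*\theta'$.
\end{itemize}

For a function $u$ on $V_0$, let $\pi_*u$ be its sum over the fibres and $\langle u \rangle_r$ the mean of $\pi_* u$ on the sphere $|w|=r$. Write $\pi_*\zeta^*\theta' = dd^c\phi$. The psh function $\phi$ on $\C^k$ is locally bounded outside a set of codimension two. Let $T(r)$ be its spherical mean, normalised by $T(1)=1$. We call $u$ \emph{small} if $\langle u^+ \rangle_r = o(T(r))$ for $\log r$ outside a set of finite measure.

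For almost every $v \in V_0$ with $|\pi(v)| \ge 1$, the segment from $\pi(v)/|\pi(v)|$ to $\pi(v)$ has a unique lift ending in $v$. Let $L(v)$ be its length for $\zeta^*\theta'$.

\begin{lemma} \label{length}
The functions $L$ and $\log|\zeta^*\theta'|$ are small.
\end{lemma}

\begin{proof}
We view $T$ as a convex increasing function of $x = \log r$, and first show that $x = o(T)$. Otherwise $T = O(x)$. Since $dd^c f^2 \le C\zeta^*\theta'$ we get $\langle f^2 \rangle_r = O(\log r)$, and then $f^2 = O(\log |w|)$ because $\pi_*f^2$ is psh. The maximum of $f$ on the fibres of $\pi$ is thus a psh function of sublogarithmic growth on $\C^k$. It is constant, so $f$ attains its maximum, contradicting $(*)$.

Set $a(x) = r^2\langle |\zeta^*\theta'| \rangle_r$ and $I(x) = \int_0^x a$. Writing $\Delta\phi$ in polar coordinates gives $I \le C(T'+T)$. By Borel's lemma we have $T' \le T^{3/2}$ and $a \le (1+I)^2$ outside a set of finite measure. By concavity of the logarithm, $\langle \log^+|\zeta^*\theta'| \rangle_r = O(\log T)$ there. Finally $T'(x-1) \le T(x)$, so the Cauchy--Schwarz inequality yields
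$$ \langle L \rangle_r \le C\int_0^x \sqrt a \le C\sqrt{x I(x-1)} + C\sqrt{I(x)} \le C\sqrt{xT} + CT^{3/4}. \qedhere $$
\end{proof}

A holomorphic map $F$ from $V_0$ to a Hilbert space is \emph{moderate} if $\|dF\|^2 \le Ce^{CL}\zeta^*\theta'$ wherever $L$ is defined. Choose a linear form $\ell$ separating the distinct values of $F$ over a general point of $\C^k$. Then $F$ factors through the normalisation $V_F$ of the image of $(\pi,\ell \circ F)$, which we call the \emph{graph} of $F$.

\begin{lemma} \label{discriminant}
Let $F$ be moderate. Then $\log\|F\|$ and $\log\|\partial F/\partial w_i\|$ are small. There is an entire function $D \ne 0$ on $\C^k$ such that $\log|D|$ is small and the vector fields $D\,\partial/\partial w_i$ are holomorphic on the smooth locus of $V_F$.
\end{lemma}

\begin{proof}
Integration along the segments gives $\log\|F\| \le CL + C$, so the first assertion follows from Lemma \ref{length}. Let $D$ be the discriminant of $\ell \circ F$ for $V_F \to \C^k$. It is a product of differences of values of $\ell \circ F$, so $\log|D|$ is small. It vanishes on the branch divisor. At a general point of the ramification divisor the map is $t = x^m$ in the normal direction, and $t\,\partial/\partial t = \frac1m x\,\partial/\partial x$ is holomorphic.
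\end{proof}

\begin{lemma} \label{nopositivity}
There is no small function $U \not\equiv -\infty$ on $V_0$ which is locally bounded above outside a set of codimension two, and satisfies $dd^cU \ge \varepsilon\zeta^*\theta$ outside a proper analytic subset for some $\varepsilon>0$.
\end{lemma}

\begin{proof}
Adding a bounded function to $U$ we may replace $\theta$ by $\theta'$. Then $\pi_*U - \varepsilon\phi$ extends to a psh function on $\C^k$. Its spherical means increase, so $\langle U \rangle_r \ge \varepsilon T(r) - C$.
\end{proof}

We apply this to Gauss maps. Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$ and $\nu: V \to \tilde X$ a dominant map from an algebroid space, with Stein factorisation $V \to V_0 \to \C^k$. Holomorphic and pluriharmonic functions on $\tilde X$ induce functions on $V_0$. Let $\beta: X \to B$ be a surjective map such that $V \to B$ factors through a map $\zeta$ as above.

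\begin{proposition} \label{gauss}
Let $\sH$ be a Hilbert space and $(z,F): \tilde X \to \C^q \times \sH$ a holomorphic map which is moderate on $V_0$, with $z$ dominant and $q \ge 0$. Suppose that the subspaces $dF(\ker dz)$, of generic dimension $p$, define a holomorphic map $\tilde X \to \PP(\bigwedge^p\sH)$. Suppose also that the pull-back of the Fubini--Study form is $\Theta + dd^c\psi$, where $\Theta$ is a smooth closed semipositive form on $X$ and $\psi$ is smooth with $\psi \circ \nu \ge -CL-C$.

Then at a general point of $X$ we have $\ker\Theta \not\subset \ker d\beta$.
\end{proposition}

\begin{proof}
Suppose the contrary, and let $m$ be the generic rank of $\Theta$. Then $\Theta^m \wedge \beta^*\theta = 0$, so for $0<\delta \le 1$
$$ \int_X (\Theta+\delta\omega)^n \ge C^{-1}\delta^{n-m}, \qquad \int_X (\Theta+\delta\omega)^{n-1} \wedge \beta^*\theta \le C\delta^{n-m}. $$
By \cite{Pop16} the difference $a-a'$ of two nef classes is big if $a^n > n\, a^{n-1} \cdot a'$. Hence the class of $\Theta + \delta\omega - \varepsilon\beta^*\theta$ is big for some $\varepsilon>0$ independent of $\delta$. In the limit we find a quasi-psh function $\varphi \le 0$ on $X$ with $\Theta + dd^c\varphi \ge \varepsilon\beta^*\theta$.

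Consider on $V_0$ the form $dz_1 \wedge \dots \wedge dz_q \wedge (dF)^p$ with values in $\bigwedge^p\sH$. It is not zero, and its values lie in the line $\bigwedge^p dF(\ker dz)$. Evaluate it on suitable vector fields given by Lemma \ref{discriminant} for $(z,F)$. We get a non-zero holomorphic map $s: V_0 \to \bigwedge^p\sH$ spanning this line, with $\log\|s\|$ small. The function
$$ U = \log\|s\|^2 - \psi + \varphi $$
on $V$ satisfies $dd^cU \ge \varepsilon\nu^*\beta^*\theta$. Being psh, it descends to $V_0$, where it is small. This contradicts Lemma \ref{nopositivity}.
\end{proof}

\section{A reduction step}

From now on $X$ is a compact K\"ahler manifold satisfying condition (3) of Theorem \ref{main}, and $\nu: V \to \tilde X$ is the dominant map. The condition is preserved by finite \'etale covers. It is also preserved by modifications of $X$, if we modify $V$ accordingly. We show in this section that $\Gamma$ is almost abelian modulo the fibre group of the Albanese map.

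\begin{proposition} \label{albanese}
The Albanese map of every finite \'etale cover of $X$ is surjective. Every almost solvable quotient of $\Gamma$ is almost abelian.
\end{proposition}

\begin{proof}
It suffices to prove the first assertion for $X$. If it fails, then by Ueno's theorem $X$ maps onto a positive-dimensional subvariety $W$ of general type in a torus. The Gauss map of $W$ is generically finite \cite[\S4]{GH79}. Let $B$ be a smooth model of $W$ on which it is holomorphic, and modify $X$ so that it maps to $B$. Take $\Sigma = \emptyset$, and let $F$ be the map from $\tilde X$ to the universal cover of the torus. Its differential is bounded with respect to $\theta$, so $(*)$ holds and $F$ is moderate. This contradicts Proposition \ref{gauss}, with $q=0$ and $\psi=0$.

An almost solvable quotient of $\Gamma$ is almost nilpotent, by Proposition \ref{growth} and the theorem of Milnor and Wolf. If the Albanese map is surjective, all torsion-free nilpotent quotients of the fundamental group are abelian \cite{Cam95}. Applying this to a finite \'etale cover gives the second assertion.
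\end{proof}

\begin{remark} \label{meridians}
Let $X \to B$ be a surjective map, smooth over a Zariski open set $B^0$. Let $\Delta \to B$ be a holomorphic disc such that $\Delta \setminus \{0\}$ maps to $B^0$. Every component of $X \times_B \Delta$ dominating $\Delta$ contains a germ of a curve which is finite over $(\Delta,0)$. Hence some power of a small loop around $0$ lifts to a loop which is contractible in $X$ and starts in a prescribed component of the fibre.
\end{remark}

\begin{theorem} \label{base}
Let $\alpha: X \to A$ be a surjective map onto a torus, with fibre group $K$. Then $\Gamma/K$ is almost abelian.
\end{theorem}

\begin{proof}
It is enough to show that $\Gamma/K$ is almost solvable. We argue by induction on $q = \dim A$, the case $q=0$ being trivial. Let $z: V \to \C^q$ lift $\alpha \circ \nu$, and let $V_1$ be the normalisation of the image of $V$ in $\C^k \times \C^q$. It is finite over $\C^k$, and it is the graph of $z$.

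{\em Step 1. An orbifold datum dominated by $V_1$.}
Let $A^0 \subset A$ be a Zariski open set over which $\alpha$ is smooth, and denote its preimages by $X^0, V^0, V_1^0$. Set $\Pi = \pi_1(A^0)$. The image $\Pi_X$ of $\pi_1(X^0)$ has finite index in $\Pi$ and surjects onto $\Gamma/K$; let $P_0$ be the kernel. Let $\Pi_1 \subset \Pi$ be the image of $\pi_1(V_1^0)$.

Since $V$ maps to $\tilde X$, the image of $\pi_1(V^0)$ lies in $P_0$. Since $V \to V_1$ is proper and surjective, this image has finite index in $\Pi_1$. Therefore
$$ P = \bigcap_{\xi \in \Pi_1} \xi P_0 \xi^{-1} $$
is a finite intersection. Its normaliser $\Pi'$ has finite index in $\Pi$ and contains $\Pi_1$, and the image $H'$ of $\Pi_1$ in $G' = \Pi'/P$ is finite.

Let $H_0 \subset H'$ be the subgroup of elements with finite conjugacy class in $G'$. Its normaliser $G''$ has finite index in $G'$ and contains $H'$. Set $G = G''/H_0$ and $H = H'/H_0$. By construction \emph{the centraliser in $G$ of every non-trivial element of $H$ has infinite index}.

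The preimage $\Pi'' \subset \Pi$ of $G''$ defines a finite \'etale cover $Z^0 \to A^0$ with a surjection $\tau: \pi_1(Z^0) \to G$. Extend it to a map $Z \to A$ from a compact K\"ahler manifold $(Z,\theta)$ such that $\Sigma = Z \setminus Z^0$ is a simple normal crossing divisor. By Remark \ref{meridians} a power of each meridian lies in all the conjugates of $P_0$, so $\tau$ is an orbifold datum. As $\Pi_1 \subset \Pi''$, the map $V_1 \to A$ lifts to a dominant meromorphic map
$$ \zeta: V_1 \dashrightarrow Z, $$
and further to $Z_G/H$. We use Section 3 for this map. The differential $dz$ is bounded with respect to $\theta$, so $(*)$ holds and $z$ is moderate.

Let $J = dz_1 \wedge \dots \wedge dz_q$, a holomorphic form on $Z$. Let $R$ be the union of the components of $\Sigma$ along which $J$ vanishes or whose meridian is non-trivial in $G$. Let $s_R$ be the product of the corresponding $s_i$.

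{\em Step 2. The divisor $R$ is not big.}
Suppose that it is. Then there are $\varepsilon>0$ and a quasi-psh function $\varphi \le 0$ on $Z$ such that $dd^c(\varphi - \log|s_R|^2) \ge 2\varepsilon\theta$ on $Z^0$. Apply Lemma \ref{poles} to the non-trivial elements of $H$, and add up the resulting functions and their $H$-translates. We obtain an $H$-invariant $\varepsilon\theta$-psh function $u \le 0$ on $Z_G$, with logarithmic poles as in that lemma along all divisors fixed by a non-trivial element of $H$. It defines a function on $V_1^0$.

Evaluating $\zeta^*J$ on $q$ suitable vector fields $D\,\partial/\partial w_i$ from Lemma \ref{discriminant}, we obtain a holomorphic function $j \ne 0$ on $V_1$ such that $\log|j|$ is small. Set
$$ U = \varphi - \log|s_R|^2 + u + 2\log|j|^2 . $$
Then $dd^cU \ge \varepsilon\zeta^*\theta$ on $V_1^0$. By \eqref{cone} we have
$$ |j|^2 \le C\,|D|^{2q}\,|s_\Sigma|\,|\zeta^*\theta'|^q . $$
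Since $\langle \log|j| \rangle_r$ is bounded below, the positive function $-\log|s_\Sigma|$ is small. Hence $U$ is small.

To contradict Lemma \ref{nopositivity} it remains to bound $U$ from above near a general point of a prime divisor $E \subset V_1$ with $\zeta(E) \subset R$. Let $m = \ord_E \zeta^*\Sigma$, and let $a$ be the vanishing order of the form $\zeta^*J$ along $E$. Then $\ord_E j \ge a$, so we are done if $m \le 2a$. Locally $J$ is the product of an equation of $\Sigma$ and a logarithmic form, and the pull-back of the latter has at most a simple pole. Thus $a \ge m-1$, which settles the case $m \ge 2$.

If $m=1$, then $\zeta$ is transversal to a single component $\Sigma_i \subset R$. If $J$ vanishes along $\Sigma_i$, then $a \ge 1$. Otherwise a small loop around $E$ maps to a meridian which is non-trivial in $G$, and its monodromy $h$ lies in $H$. The lift of $\zeta$ then approaches a component of the preimage of $\Sigma_i$ which is fixed by $h$. So $u \le \log|s_i|^2$, and again $U$ is bounded above.

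{\em Step 3. Conclusion.}
We apply Kawamata's theorem \cite[Thm.23]{Kaw81} to the Stein factorisation of $Z \to A$. Up to finite \'etale cover and modification, the Iitaka fibration of $Z$ is a bundle of tori over a projective variety of general type, and the fibres $A'$ are \'etale over translates of a subtorus of $A$. On a general $A'$ the representation $\tau$ is defined on a Zariski open set. It extends to $A' \setminus R'$, where $R'$ is the union of the divisors with non-trivial meridian.

Suppose that $R'$ is ample, or that $A'$ is a point. On a smooth model where the fibration is holomorphic, the divisor defined like $R$ contains the strict transform of $R'$ and all exceptional divisors over $A'$. Thus it is big on the general fibre. It also contains the support of the canonical divisor ${\rm div}\, J$, so it is big. Pushing forward we see that $R$ is big, contrary to Step 2.

Hence $R'$ is invariant under a positive-dimensional subtorus. A general translate of this subtorus misses $R'$, so it has abelian monodromy in $G$. As $A$ has only countably many subtori, we find a subtorus $A_1 \ne 0$ of $A$ with the following property. If $\Pi_2 \subset \Pi$ is the normal subgroup given by $\pi_1((A_1+a) \cap A^0)$ for general $a$, then $\tau(\Pi_2 \cap \Pi'')$ is almost abelian.

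Since $H_0$ is finite and $P \subset P_0$, the image of $\Pi_2 \cap \Pi_X$ in $\Gamma/K$ is almost solvable. This image is $K_1/K$, where $K_1$ is the fibre group of $X \to A/A_1$. By induction $\Gamma/K_1$ is almost solvable, hence so is $\Gamma/K$.
\end{proof}

\section{The fibre group}

\subsection{A Hodge-theoretic argument}

Let $\alpha: X \to A$ be a surjective map onto a torus of dimension $q$, smooth over $A^0$, and let $z$ be linear coordinates on $A$. Let $G$ be a quotient of $\Gamma$ and $N \subset G$ the image of the fibre group. By a \emph{fibre} of $X^0$ or $X_G^0$ we mean a connected component of a fibre over $A^0$; let $d$ be its dimension. Our goal is to turn the cohomology of $N$ into functions on $X_G$.

\begin{proposition} \label{functions}
Suppose that $N$ is infinite and that all its subgroups of finite index have finite abelianisation. Then there exist a unitary representation $(\rho,\sH)$ of $G$, a non-zero equivariant holomorphic relative $1$-form $\sigma$ on $X_G^0$ with values in $\sH$, and pluriharmonic maps $F_g: X_G \to \sH$ for $g \in N$, such that:
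\begin{enumerate}
\item $\sH$ has no non-zero finite-dimensional $N$-invariant subspace;
\item $\sigma \wedge dz_1 \wedge \dots \wedge dz_q$ extends holomorphically to $X_G$;
\item $\partial F_g = (\rho(g)-1)\sigma$ along the fibres;
\item $F_{gh} = F_g + \rho(g)F_h$ and $F_g \circ \gamma = \rho(\gamma)F_{\gamma^{-1}g\gamma}$ for $g,h \in N$ and $\gamma \in G$.
\end{enumerate}
\end{proposition}

The first step of the proof is a version of the theorem of the fixed part \cite{Sch73}. For the use of the reciprocal of the energy compare \cite{KWZ20}.

\begin{proof}
{\em Step 1. The Hodge decomposition is constant.}
Let $\rho$ be any unitary representation of $G$. The reduced cohomology groups $\bar H^1(X_t,\rho)$ of the fibres form a local system. Every class has a unique harmonic representative, and this depends smoothly on $t$. Indeed in a smooth trivialisation it is obtained by projecting orthogonally to a fixed closed subspace, the closure of the exact forms, for a smooth family of scalar products; then elliptic regularity applies.

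By the K\"ahler identities a harmonic form is the sum of a closed holomorphic and a closed antiholomorphic form. Thus $\bar H^1 = H^{1,0} \oplus H^{0,1}$. The decomposition is orthogonal for the flat hermitian form $S(u,v) = i\int u \wedge \bar v \wedge \omega^{d-1}$, which is $\|\cdot\|^2$ on $H^{1,0}$ and $-\|\cdot\|^2$ on $H^{0,1}$. By Cartan's formula, the derivative $\partial_{\bar t}$ of a section of $H^{1,0}$ is represented by a closed $(1,0)$-form. This form is harmonic, and it vanishes exactly when the section is holomorphic as a relative form. The conjugate statement holds for $H^{0,1}$.

A non-zero class $v \in \bar H^1(N,\rho)$ defines a non-zero flat section $v = \sigma + \sigma'$ on the space of fibres of $X_G^0$. Set $E = \|\sigma\|^2 + \|\sigma'\|^2 = S(\sigma-\sigma',v)$. Along a holomorphic disc put
$$ a = \partial_t\sigma = -\partial_t\sigma' \in H^{0,1}, \qquad b = \partial_{\bar t}\sigma = -\partial_{\bar t}\sigma' \in H^{1,0}. $$
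Then $E_t = 2S(a,\sigma')$ and $E_{\bar t} = 2S(b,\sigma)$. Differentiating $S(a,\sigma) = S(b,\sigma') = 0$ gives $E_{t\bar t} = 2(\|a\|^2+\|b\|^2)$. Hence
$$ |E_t|^2 \le 4\,\|a\|\,\|b\|\,\|\sigma\|\,\|\sigma'\| \le \tfrac12 E\,E_{t\bar t}, $$
which says that $-1/E$ is psh. Its pull-back extends to a negative psh function on $\tilde X$. So $E$ is constant and $a=b=0$.

This has three consequences. First, $\|v\|^2 = E$ is a $G$-invariant norm on $\bar H^1(N,\rho)$. Second, $\sigma$ is holomorphic and $\sigma'$ is antiholomorphic on $X_G^0$. The form $\sigma+\sigma'$ is exact on each fibre of $X_G^0$, being a limit of such forms. Therefore
$$ \delta_v(y,y') = \int_{y'}^{y} (\sigma+\sigma') $$
is a pluriharmonic function on the manifold of pairs of points in the same fibre. On compact sets it is bounded by $C\|v\|$. Third, the class in $H^2(X_t,\R)$ of the semipositive form $\eta = i\sigma \wedge \bar\sigma - i\sigma' \wedge \bar\sigma'$ is locally constant.

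{\em Step 2. Choice of the representation.}
The group $N$ is infinite, finitely generated and amenable, so there is a non-zero class $v_0 \in \bar H^1(N,\rho_0)$ for some unitary $\rho_0$. Induce $\rho_0$ to $G$. The translates of $v_0$ under $G/N$ are orthogonal and have the same norm. Summing them over F\o lner sets we obtain classes $v_i$ of norm one with $\|\gamma v_i - v_i\| \to 0$ for all $\gamma \in G$.

Let $(\rho,\sH)$ be an ultrapower of the induced representation and $\delta$ the ultralimit of the $\delta_{v_i}$. By the Cauchy estimates $\delta$ is pluriharmonic, and its derivatives are the ultralimits of the derivatives. It satisfies
$$ \delta(y,y'') = \delta(y,y') + \delta(y',y''), \qquad \delta(\gamma y,\gamma y') = \rho(\gamma)\delta(y,y'). $$
Write again $\sigma+\sigma'$ for its derivative along the fibres. It has energy one on each $X_t$, and the class of $\eta$ is locally constant.

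A finite-dimensional unitary representation of $N$ has almost solvable image. By our hypothesis the image is finite, and $H^1$ vanishes. The component of $\sigma+\sigma'$ in such a subrepresentation is harmonic and exact on $X_t$, hence zero. Passing to the orthogonal complement of these subrepresentations, which is $G$-invariant, we obtain (1). Replacing $\sH$ by its conjugate if necessary, we have $\sigma \ne 0$. By Fubini's theorem the form in (2) is square integrable on $X^0$, so it extends. The maps $F_g(y) = \delta(gy,y)$ satisfy (3) and (4) on $X_G^0$.

{\em Step 3. Extension across the singular fibres.}
It suffices to show that $F_g$ is locally bounded above the general point of each prime divisor in $X \setminus X^0$. By Hironaka's flattening theorem, such a divisor dominates a divisor on a modification of the Stein factorisation of $\alpha$. Apply semistable reduction near a general point of the latter. We are reduced to a proper K\"ahler family $\mathcal X$ with connected fibres over a small polydisc, given locally by $t_1 = x_1 \cdots x_m$ in coordinates $x_1,\dots,x_{d+1},t_2,\dots,t_q$. Since the class of $\eta$ is locally constant, the energy of $\sigma+\sigma'$ on the fibres is constant for the new K\"ahler form as well.

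Let $\mathcal Y$ be a component of the cover of $\mathcal X$ induced by $X_G$. The family has a section $\epsilon$ through a point with $m=1$. Thus $\mathcal Y$ has group $N$ and connected general fibres. Its divisor $t_1=0$ is connected, because $\mathcal X$ retracts onto $t_1=0$. Set $F = \delta(\cdot,\epsilon)$, so that $F_g = F \circ g - F$. We claim that
\begin{equation} \label{sqrtlog}
\|F\| = O\big(\sqrt{-\log|t_1|}\big)
\end{equation}
near every point of $\mathcal Y$ with $m=1$.

Near such a point the derivative of $F$ along the fibres is bounded, by the mean value inequality. So \eqref{sqrtlog} holds near the section, and if it holds at one such point of a component of $t_1=0$, it holds at all of them. Consider now a chart with $t_1 = x_1x_2$. For every $t$ we can fix $x_3,\dots,x_{d+1}$ so that $F$ has uniformly bounded Dirichlet integral on the annulus $|t_1| \le |x_1| \le 1$. By the Cauchy--Schwarz inequality, $F$ varies by $O(\sqrt{-\log|t_1|})$ along some radius. Hence \eqref{sqrtlog} passes from a component to its neighbours, and the claim follows.

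A psh function with the growth \eqref{sqrtlog} is locally bounded above, and sets of codimension two are removable for psh functions. Thus $\|F\|$ is locally bounded on $\mathcal Y$.
\end{proof}

\subsection{The Gauss map}

We now combine these functions with Proposition \ref{gauss}.

\begin{theorem} \label{abelian}
The group $\Gamma$ is almost abelian.
\end{theorem}

\begin{proof}
By Proposition \ref{albanese} the irregularity of the finite \'etale covers of $X$ is bounded, so we may assume that it is maximal for $X$. Suppose that $\Gamma$ is not almost abelian. Finitely generated almost abelian groups are finitely presented. By Zorn's lemma $\Gamma$ therefore has a quotient $G$ which is not almost abelian, but all of whose proper quotients are. By Proposition \ref{albanese}, $G$ has no non-trivial almost solvable normal subgroup.

Let $\beta: X \to B$ be the Shafarevich map of $G$ \cite{Cam94, Kol93}. Its fibre group has finite image in $G$, and it contracts every subvariety through a very general point whose normalisation has finite image in $G$. After modifications, $\beta$ is a holomorphic map with connected fibres onto a K\"ahler manifold $(B,\theta)$, smooth outside a simple normal crossing divisor $\Sigma$. The image of its fibre group is normal in $G$, hence trivial. By Remark \ref{meridians} we obtain an orbifold datum $\pi_1(B \setminus \Sigma) \to G$.

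The fibres of $V \to V_0$ have compact image in $\tilde X$, so the general one is contracted by $\beta$. This gives a dominant map $\zeta: V_0 \dashrightarrow B$, which lifts to $B_G$.

{\em Step 1. Proposition \ref{functions} applies.}
Let $A$ be the Albanese torus of $B$. The map $\alpha: X \to A$ is surjective by Proposition \ref{albanese}. Let $K$ be its fibre group and $N$ the image in $G$. By Theorem \ref{base} the group $G/N$ is almost abelian, so $N$ is infinite.

Suppose that some subgroup $N_1 \subset N$ of finite index has infinite abelianisation. As $N$ is finitely generated, we may take $N_1$ characteristic. The group $G/[N_1,N_1]$ is almost solvable, hence almost abelian. So there is a subgroup $\Gamma_1 \subset \Gamma$ of finite index with a homomorphism to $\R$ which factors through the image in $G$ and does not vanish on $K \cap \Gamma_1$. By maximality of the irregularity it extends to $\Gamma$, and the extension factors through $G$. Since the meridians have finite order in $G$, it comes from $H^1(B,\R) = H^1(A,\R)$. Thus it vanishes on $K$, a contradiction.

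Let $\rho$, $\sigma$ and $F_g$ be given by Proposition \ref{functions}, and let $p \ge 1$ be the generic rank of $\sigma$. By property (2), the images of $\sigma$ define an equivariant meromorphic map
$$ \mu: X_G \dashrightarrow \PP(\textstyle\bigwedge^p\sH). $$
After principalising the ideal generated by its coordinates, which is defined on $X$, we may assume that $\mu$ is holomorphic. The pull-back $\Theta$ of the Fubini--Study form is a smooth semipositive form on $X$.

{\em Step 2. At a general point $\ker\Theta \subset \ker d\beta$.}
Let $X^1 \subset X$ be the Zariski open set where $\mu$ has maximal rank $m$. The germs of $m$-dimensional submanifolds traced out by $\mu$ on $X_G^1$ form a connected K\"ahler manifold $M$, which is Hausdorff by the identity theorem. We have an equivariant submersion $X_G^1 \to M$, and $G$ acts on $M$ by holomorphic isometries.

This action is faithful. Otherwise it factors through an almost abelian group, so a subgroup of finite index of $N$ acts trivially. This subgroup preserves the image of $\sigma$ at a general point, contradicting property (1).

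Let $\bar G^0$ be the identity component of the closure of $G$ in the Lie group of isometries of $M$. The group $G \cap \bar G^0$ is amenable, so the adjoint representation shows that it is almost solvable. It is normal in $G$, hence trivial. Thus $G$ is discrete. It acts properly discontinuously on $M$, and freely outside a proper analytic subset.

Since $\int_X \Theta^m \wedge \omega^{n-m}$ is finite, almost all fibres of $X^1 \to M/G$ have finite volume. By Bishop's theorem their closures in $X$ are analytic. The components of these fibres lift to $X_G$, so almost all of them are contracted by $\beta$. Their tangent spaces are the kernels of $\Theta$.

{\em Step 3. The contradiction.}
A pluriharmonic map on $X_G$ is constant on the compact fibres of $X_G \to B_G$. It therefore induces a pluriharmonic map in the coordinates $t_j^{1/e}$, where the Cauchy estimates bound its differential with respect to $\theta'$. Apply this first to the primitive of a non-zero harmonic $1$-form with coefficients in a unitary representation of $G$, which exists because $G$ is infinite and amenable. The norm of the form is $G$-invariant, so it is bounded for $\theta'$. Taking a real coordinate, we obtain $(*)$.

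Let $g_1,\dots,g_l$ generate $N$. Conjugation by $\gamma \in G$ multiplies lengths in $N$ by at most $e^{C|\gamma|}$. By property (4) we get $\|F_{g_i}(\gamma y)\| \le Ce^{C|\gamma|}$ for $y$ in a given compact set. If $\gamma y$ is the image of a point of $V$, then $|\gamma| \le CL+C$ at this point. Hence a holomorphic primitive $F: \tilde X \to \sH^l$ of $(\partial F_{g_1},\dots,\partial F_{g_l})$ is moderate, and so is $z$.

By property (3) we have $dF(\ker dz) = Q({\rm im}\,\sigma)$, where $Q = (\rho(g_i)-1)_i: \sH \to \sH^l$. This operator is injective by property (1). So the pull-back of the Fubini--Study form in Proposition \ref{gauss} is $\Theta + dd^c\psi$, with the smooth function
$$ \psi(y) = \log\|(\textstyle\bigwedge^pQ)\xi\|^2, \qquad \xi \in \mu(y), \ \|\xi\|=1. $$
Each $g_i$ is a word of length at most $e^{C|\gamma|}$ in the elements $\gamma^{-1}g_j\gamma$. Thus $\|Q\rho(\gamma)x\| \ge C^{-1}e^{-C|\gamma|}\|Qx\|$ for all $x \in \sH$, and so $\psi \circ \nu \ge -CL-C$. Now Proposition \ref{gauss} contradicts Step 2.
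\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Obviously (1) implies (2). Let $u$ be a negative psh function on an algebroid space. Its maximum on the general fibres over $\C^k$ extends to a negative psh function on $\C^k$, which is constant. So $u$ attains its maximum and is constant. Hence (2) implies (3).

Theorem \ref{abelian} and Proposition \ref{albanese} show that (3) implies (4). Finally let $X'$ be a cover as in (4), with Albanese torus $A$ of dimension $q$. Then $\pi_1(X') \simeq \pi_1(A)$, so $\tilde X = X' \times_A \C^q$ maps properly onto $\C^q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cormain}]
Suppose that $\tilde X$ is finite over $\C^n$, and let $X' \to A$ be as above. Its fibres lift to $\tilde X$, which has no compact subvariety of positive dimension. So the map is finite. The converse is clear. If $\tilde X$ is contractible, then $X' \to A$ is a homotopy equivalence. It is therefore finite of degree one, hence biholomorphic.
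\end{proof}

\end{document}
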